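\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\cO{\mathcal{O}}
\def\fg{\mathfrak{g}}
\def\ft{\mathfrak{t}}
\def\fc{\mathfrak{c}}
\def\fn{\mathfrak{n}}
\def\fK{\mathfrak{K}}
\def\tr{\operatorname{tr}}
\def\inv{\operatorname{inv}}
\def\Gal{\operatorname{Gal}}
\def\cusp{\mathrm{cusp}}
\def\un{\mathrm{un}}
\def\bs{\backslash}

\title[Cuspidal cohomology of Chevalley groups]
{A non-vanishing theorem for the cuspidal cohomology of Chevalley groups over arbitrary number fields and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

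\begin{abstract}
Let $G$ be a split, simply connected, almost simple group over an arbitrary number field, other than $SL_{2m+1}$. We prove that the congruence subgroups of $G$ of deep enough level have non-zero cuspidal cohomology, with trivial coefficients and more generally in every self-dual parallel weight. This settles the non-vanishing problem of Borel, Labesse and Schwermer for these groups, which include the five split exceptional groups. We carry a cusp form attached to Hecke characters along a chain of endoscopic groups. At each step an unstable test function singles out one endoscopic term of the trace formula, and a positivity argument shows that this term is not zero. As an application, we obtain cohomology in regular weights for all forms of $G_2$, $F_4$ and $E_8$, and in particular for finite index subgroups of every lattice in $G_2(\C)$, $F_4(\C)$ or $E_8(\C)$.
\end{abstract}

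\maketitle
\tableofcontents

\section{Introduction}

The cohomology of an arithmetic group contains a distinguished subspace which is represented by cusp forms. A basic problem, studied systematically by Borel, Labesse and Schwermer \cite{BLS}, is to show that for a semisimple group $G$ over a number field $F$ this subspace is non-zero for some congruence subgroup. When $G(F\otimes\R)$ has discrete series, this follows from limit multiplicity theorems (cf.\ \cite{Cl1}, \cite{Sa}). Otherwise the Euler characteristic vanishes, and the identity term of the trace formula gives no information.

In \cite{RS} and \cite{BLS} the Euler characteristic is replaced by the Lefschetz number of a rational automorphism which acts as a Cartan involution at infinity. This solves the problem for split groups over totally real fields and CM fields. A general number field has no automorphism which induces complex conjugation, and then the method does not apply. Functoriality gives a second approach. It was used by Labesse and Schwermer \cite{LS} for $SL_2$ and $SL_3$, and by Clozel \cite{Cl2}, who treated $SL_{2m}$ over every number field by automorphic induction. For classical groups one can combine Clozel's forms with automorphic descent \cite{GRS}. As far as we know, the problem has remained open for $F_4$, $E_6$, $E_7$ and $E_8$ over a general number field.

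In this paper we solve it by an argument which is uniform in the group and in the field. We first introduce some notation. Let $F$ be a number field, $\A$ its ring of adeles, and $F_\infty=F\otimes\R$. Let $G$ be a split, simply connected, almost simple group over $F$, with Weyl group $W$ and longest element $w_0$. For a dominant weight $\mu$, let $V_\mu$ be the irreducible representation with highest weight $\mu$, and put
$$E_\mu=\bigotimes_{\tau:F\hookrightarrow\C}V_\mu^\tau .$$
Let $\fg_\infty$ be the Lie algebra of $G(F_\infty)$ and $K_\infty$ a maximal compact subgroup. For a congruence subgroup $\Gamma\subset G(F)$, put
$$H^*_\cusp(\Gamma,E_\mu)=H^*\big(\fg_\infty,K_\infty;L^2_\cusp(\Gamma\bs G(F_\infty))^\infty\otimes E_\mu\big).$$
By \cite{Bo} this is a subspace of $H^*(\Gamma,E_\mu)$. We use the same notation for the inner forms of $G$.

\begin{thm}\label{main}
Let $F$ be any number field. Assume that $G$ is not of the form $SL_{2m+1}$, and that $-w_0\mu=\mu$. Then $G(\A)$ has a cuspidal automorphic representation $\pi$ with $H^*(\fg_\infty,K_\infty;\pi_\infty\otimes E_\mu)\ne0$. Consequently $\dim H^*_\cusp(\Gamma,E_\mu)$ is unbounded as $\Gamma$ runs over the congruence subgroups. In particular, $H^*_\cusp(\Gamma,\C)\neq0$ for all $\Gamma$ of deep enough level.
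\end{thm}

\begin{remark}
The condition $-w_0\mu=\mu$ is necessary, by \cite[II.6.12]{BW}.
\end{remark}

The cusp forms which we construct can be moved to inner forms.

\begin{thm}\label{inner}
Assume that $-1\in W$ and that $\mu$ is regular. Let $G'$ be an inner form of $G$ whose class in $H^1(F,G_{\rm ad})$ is trivial at every finite place, and such that $G'(F_\infty)$ is not compact. Then $\dim H^*_\cusp(\Gamma,E_\mu)$ is unbounded as $\Gamma$ runs over the congruence subgroups of $G'(F)$. The condition at the finite places holds for every $F$-group of type $G_2$, $F_4$ or $E_8$.
\end{thm}

\begin{cor}\label{lattice}
Let $\Lambda$ be a lattice in $G_2(\C)$, $F_4(\C)$ or $E_8(\C)$. There are a finite index subgroup $\Lambda_0$ and a non-trivial irreducible finite-dimensional representation $E$ of $\Lambda_0$ such that $\dim H^*(\Gamma,E)$ is unbounded as $\Gamma$ runs over the finite index subgroups of $\Lambda_0$.
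\end{cor}

\begin{remark}
We do not solve the problem of \cite{BLS} for all semisimple groups. We prove nothing for $SL_{2m+1}$, for outer forms, or for inner forms which are non-split at a finite place. For the non-split groups of Theorem \ref{inner} we do not obtain trivial coefficients.
\end{remark}

Let us explain the proof. We choose split groups $G=G_0,G_1,\dots,G_\ell$, each endoscopic for the preceding one, such that $G_\ell$ is a quotient of a product of groups $SL_{2m}$. On $G_\ell$ we construct a cusp form as in \cite{Cl2}. To pass from $G_{i+1}$ to $G_i$, we choose a test function for which the whole trace formula of $G_i$ equals the contribution of $G_{i+1}$. The main difficulty is that no multiplicity formula is known for the intermediate groups, so that different cusp forms on $G_{i+1}$ might cancel. We exclude this by arranging that all of them contribute with the same sign. The local conditions which ensure this are inherited by the new form on $G_i$, so the step can be repeated.

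Several ingredients have a long history. Auxiliary places are used to isolate an endoscopic group in \cite{Ha} and \cite{Wa}. Test functions coming from Fourier transforms on the Lie algebra go back to Harish-Chandra and Howe; for their use in endoscopy see \cite{Wa} and \cite{KV}. The functions of Section \ref{split} are a form of Labesse's elementary functions \cite{La}. We need only the stabilization of the strongly regular elliptic terms, and so the weighted fundamental lemma plays no role.

The paper has the following plan. In Section \ref{prelim} we construct the groups $G_i$ and recall the facts on transfer which we use. In Section \ref{local} we define the test functions at the finite places. In Section \ref{base} we construct the cusp form on $G_\ell$. In Section \ref{trace} we compare the trace formulas of $G_i$ and $G_{i+1}$. Theorem \ref{main} is proved in Section \ref{proof}, and Theorem \ref{inner} and Corollary \ref{lattice} in Section \ref{appl}.

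\section{Preliminaries for endoscopic groups}\label{prelim}

From now on $G$ and $\mu$ are as in Theorem \ref{main}. Let $T$ be a split maximal torus, with roots $\Phi$ and coroots $\Phi^\vee$, and let $\rho$ be half the sum of the positive roots. Note that $X_*(T)=\Z\Phi^\vee$.

\subsection{A chain of root systems}
We choose a subsystem $\Psi^\vee\subset\Phi^\vee$ of full rank according to the type of $\Phi^\vee$.
\begin{center}
\begin{tabular}{l|l}
$\Phi^\vee$ & $\Psi^\vee$ \\ \hline
$A_r$, $r$ odd & $A_r$\\
$B_r$ & $\pm e_1\pm e_2,\ \pm e_3\pm e_4,\dots$, together with $\pm e_r$ if $r$ is odd\\
$C_r$ & $\pm2e_1,\dots,\pm2e_r$\\
$D_r$ & $D_2+\dots+D_2$ if $r$ is even, \ $D_2+\dots+D_2+D_3$ if $r$ is odd\\
$G_2$ & $2A_1$ (one long, one short)\\
$F_4$ & $4A_1$ (all long)\\
$E_6$, $E_7$, $E_8$ & $A_5+A_1$, \ $7A_1$, \ $8A_1$
\end{tabular}
\end{center}
Here $D_2=2A_1$ and $D_3=A_3$. In each case the components of $\Psi^\vee$ have type $A_{n_j-1}$ with $n_j$ even, and
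\begin{equation}\label{index}
\Phi^\vee\cap\Z\Psi^\vee=\Psi^\vee,\qquad [\Z\Phi^\vee:\Z\Psi^\vee]\ \text{is a power of }2 .
\end{equation}
Let $\Psi\subset\Phi$ be the corresponding set of roots. In its $j$-th component take the roots $\beta_{j,a}=e_a-e_{n_j+1-a}$, $1\le a\le n_j/2$, in the standard coordinates of $A_{n_j-1}$. Let $\mathcal B$ be the set of all the $\beta_{j,a}$. They are mutually orthogonal.

The product $w_{\mathcal B}$ of the reflections in the elements of $\mathcal B$ is conjugate to $w_0$. Indeed, it is $-1$ when all $n_j=2$. For $A_r$ and $D_r$ the claim is clear in coordinates. For $E_6$, both elements belong to the unique class of involutions of type $4A_1$. Since $w_0(\mu+\rho)=-(\mu+\rho)$, we can fix
\begin{equation}\label{lambda}
\lambda\in W(\mu+\rho)\quad\text{with}\quad w_{\mathcal B}\lambda=-\lambda .
\end{equation}
Thus $\lambda=\frac12\sum_{\beta\in\mathcal B}k_\beta\beta$, where $k_\beta=\langle\lambda,\beta^\vee\rangle\in\Z$.

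\begin{lem}\label{parity}
If $\mathcal B'\subset\mathcal B$ and $\sum_{\beta\in\mathcal B'}\beta^\vee\in2X_*(T)$, then $\sum_{\beta\in\mathcal B'}(k_\beta+1)$ is even.
\end{lem}

\begin{proof}
The sum of the $k_\beta$ is even because $\lambda\in X^*(T)$. Let $q$ be the $W$-invariant quadratic form which takes the value $1$ on the short coroots. It is integral on $X_*(T)$, so $\sum_{\mathcal B'}q(\beta^\vee)\equiv0\bmod4$. By the table, the values $q(\beta^\vee)$ for $\beta\in\mathcal B$ are all $1$, or are all $2$ except for at most one value $1$, or are the two numbers $1$ and $3$. In each case $|\mathcal B'|$ is even.
\end{proof}

Put $\Phi_0^\vee=\Phi^\vee$. Suppose that $\Phi_i^\vee\supsetneq\Psi^\vee$ has been defined. By \eqref{index}, $\Z\Phi_i^\vee/\Z\Psi^\vee$ has a character of order $2$. Extend it to an element $s_i$ of $\widehat T=\operatorname{Hom}(X_*(T),\C^\times)$, and put
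$$\Phi_{i+1}^\vee=\{\alpha^\vee\in\Phi_i^\vee\mid s_i(\alpha^\vee)=1\}\subsetneq\Phi_i^\vee .$$
The process ends with $\Phi_\ell^\vee=\Psi^\vee$. Let $G_i$ be the Chevalley group with root datum $(X^*(T),\Phi_i,X_*(T),\Phi_i^\vee)$, and let $\fg_i$ be its Lie algebra and $W_i$ its Weyl group. Then $\widehat G_{i+1}$ is the connected centralizer of $s_i$ in $\widehat G_i$. Hence $G_{i+1}$ is the group of an elliptic endoscopic datum $\mathfrak e_i$ of $G_i$, and we use the obvious embedding of $L$-groups. Note that $s_i^2$ is central in $\widehat G_i$, and that
$$G_\ell=\Big(\prod_jSL_{n_j}\Big)/Z$$
for a central subgroup $Z$ killed by $12$. (In type $A$ we have $\ell=0$ and $Z=1$.)

Put $\ft=\operatorname{Lie}T$ and $\fc_i=\ft/W_i$. We have the Chevalley maps $\fg_i\to\fc_i$ and finite maps $\fc_{i+1}\to\fc_i$. Fix a non-degenerate $W$-invariant form $B$ on $\ft$, and extend it to an invariant form on each $\fg_i$.

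\subsection{Transfer}\label{transfer}
We normalize orbital integrals by the factor $|D|^{1/2}$, where $D$ is the Weyl discriminant, and we omit $\Delta_{IV}$ from the transfer factors. On a maximal torus over a local field we use the measure defined by a generator of the top exterior power of its character lattice. With these conventions, the orbital integral $I(X,\varphi)$ on a $p$-adic Lie algebra is, up to a positive constant independent of $X$, the integral of $\varphi$ over the orbit of $X$ for the fibre measure of the Chevalley map. Local transfer factors are only specified up to non-zero constants, and so is the notion of matching. When a function varies in a family, the constant is kept fixed.

Let $k$ be $F$ or a $p$-adic completion of $F$, and let $T'$ be an anisotropic maximal torus of $G_i$ over $k$. Since $G_i$ is split and semisimple, the group of endoscopic characters is
$$\fK(T'/k)=\widehat{T'}^{\Gal(\bar k/k)}/Z(\widehat G_i).$$
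For $p$-adic $k$, it is dual to the group which parametrizes the conjugacy classes in the stable class of a strongly regular element of $T'(k)$, or of a regular element of its Lie algebra. An element $\kappa$ determines an endoscopic datum $(s,\varrho)$, where $s\in\widehat T$ and $\varrho$ is a homomorphism from $\Gal(\bar k/k)$ to the component group of the centralizer of $s$. It factors through the splitting field of $T'$. In this notation $\mathfrak e_i=(s_i,1)$.

We use the following known results. In (T1)--(T3), $k$ is a $p$-adic field.

\begin{enumerate}
\item[(T1)] (\cite[Theorem 5.1]{Ko3}) There is a Kostant section $c\mapsto X_c$ of $\fg_i\to\fc_i$ such that the transfer factor for $\mathfrak e_i$ is $\Delta(Y,X)=\kappa_Y(\inv(X_c,X))$. Here $Y\in\fg_{i+1}(k)$ and $X\in\fg_i(k)$ have the same regular semisimple image $c\in\fc_i(k)$, and $\kappa_Y$ is the character defined by $s_i$. (It has order at most $2$, so the choice between $\kappa_Y$ and its inverse does not matter.)

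\item[(T2)] (\cite{Wa} and \cite{Ngo}; see also \cite{KV}) For any endoscopic datum, if two functions on the Lie algebras match, then so do their Fourier transforms.

\item[(T3)] (\cite[\S2]{Wa}) The transfer factor on the Lie algebras is invariant under scaling by squares. Near $0$ it corresponds under $\exp$ to the transfer factor on the groups.

\item[(T4)] (\cite{Ngo}, \cite{Wa2}, \cite{Ha}) For almost all $v$, the characteristic functions of $G_i(\cO_v)$ and $G_{i+1}(\cO_v)$ match. Moreover, by \cite[Proposition 7.5]{Ko1}, the $\kappa$-orbital integrals of the characteristic function of $G_i(\cO_v)$ vanish when the datum of $\kappa$ is ramified.

\item[(T5)] (\cite{Sh}, \cite{CD}, \cite[Chapter IV]{MW2}) Every $K$-finite function in $C_c^\infty(G_i(F_\infty))$ matches a $K$-finite function in $C_c^\infty(G_{i+1}(F_\infty))$. Matching is characterized by identities between tempered characters, and these respect infinitesimal characters. If a finite linear combination of irreducible characters kills all $K$-finite functions with vanishing stable orbital integrals, then it is stable, that is, constant on the strongly regular stable classes.
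\end{enumerate}

Finally, over every completion of $F$, the transfer factor for $\mathfrak e_i$ is constant on related strongly regular elements of the split torus $T$. This is immediate from its definition, with trivial $\chi$-data.

\section{Test functions and some calculations}\label{local}

In this section $k$ is a $p$-adic completion of $F$, with ring of integers $\cO$ and uniformizer $\varpi$. Let $\psi$ be an additive character of conductor $\cO$.

\subsection{Fourier transforms}
Let $\varphi\in C_c^\infty(\fg_i(k))$. Choose a lattice $L$ under which $\varphi$ is invariant by translation, and let $L^*$ be its dual for $\psi\circ B$. Let $t\in k^{\times}$ be a small square. By the Campbell--Hausdorff formula, $J_t=\exp(tL^*)$ is a compact open subgroup of $G_i(k)$, and for each $X$ in the support of $\varphi$,
$$\psi_X(\exp Y)=\psi(B(t^{-1}X,Y))$$
is a character of $J_t$. Indeed, the commutator terms are $O(t^2)$. We put
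$$f_t[\varphi]=\sum_{X\in\fg_i(k)/L}\varphi(X)\,\overline{\psi_X}\cdot1_{J_t}.$$
Then $f_t[\varphi]\circ\exp$ is a positive multiple of the Fourier transform of $X\mapsto\varphi(tX)$ with respect to $\overline\psi$. For every admissible representation $\pi$ we have
\begin{equation}\label{positive}
\tr\pi(f_t[\varphi])=\operatorname{vol}(J_t)\sum_{X\in\fg_i(k)/L}\varphi(X)\dim\operatorname{Hom}_{J_t}(\psi_X,\pi).
\end{equation}
When we consider several functions on $\fg_i(k)$, we use the same $L$ for all of them.

\begin{lem}\label{fourier}
The following statements hold for all sufficiently small squares $t$.
\begin{enumerate}
\item If $\varphi\ge0$, then $\tr\pi(f_t[\varphi])\ge0$ for all $\pi$. The inequality is strict if $\tr\pi(f_t[\varphi'])\neq0$, where $\varphi'$ is a given function with $\operatorname{supp}\varphi'\subset\operatorname{supp}\varphi$.
\item If $\varphi$ is supported on the regular elliptic set, then $f_t[\varphi]$ is a supercusp form.
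\item If $\varphi$ and $\varphi^H$ match for a given endoscopic datum, then so do $f_t[\varphi]$ and $f_t[\varphi^H]$. This includes the case $\varphi^H=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{positive}, and (3) from (T2) and (T3). For (2), let $N$ be the unipotent radical of a proper parabolic subgroup $P$. For $X\in\operatorname{supp}\varphi$, the coset $X+L$ consists of regular elliptic elements, so it does not meet $\operatorname{Lie}P=(\operatorname{Lie}N)^\perp$. By duality, $\psi_X$ is non-trivial on $J_t\cap N(k)$. This applies to every conjugate of $N$. Hence $\int_{N(k)}(\overline{\psi_X}1_{J_t})(xny)\,dn=0$ for all $x,y$.
\end{proof}

For a compact open subset $\Omega\subset\fc_0(k)$, let $\Omega_i$ be its preimage in $\fc_i(k)$. It is compact and open.

\subsection{Elliptic functions}
Let $X^0\in\fg_\ell(k)$ be an elliptic element whose image in $\fc_0(k)$ is regular semisimple. Let $\Omega$ be a compact open neighborhood of this image consisting of regular elliptic classes. Each $\Omega_i$ then consists of regular elliptic classes.

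\begin{lem}\label{elliptic}
There are functions $\varphi_i\ge0$ $(0\le i\le\ell)$ and $\varphi_i^\un$ $(0\le i<\ell)$ in $C_c^\infty(\fg_i(k))$, supported above $\Omega_i$, with the following properties.
\begin{enumerate}
\item $\varphi_\ell(X^0)>0$, and $\operatorname{supp}\varphi_i^\un\subset\operatorname{supp}\varphi_i$.
\item The $\kappa$-orbital integrals of $\varphi_i$ vanish for $\kappa\ne1$.
\item The $\kappa$-orbital integrals of $\varphi_i^\un$ vanish unless the datum of $\kappa$ is equivalent to $\mathfrak e_i$.
\item $\varphi_i^\un$ matches $\varphi_{i+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\varphi^0_i\ge0$ in $C_c^\infty(\fg_i(k))$, supported above $\Omega_i$, whose support meets every $G_i(k)$-orbit above $\Omega_i$. We take $\varphi^0_\ell(X^0)>0$. If $h$ is a locally constant invariant function above $\Omega_i$, then the function $\varphi_i^0\,h/I(\cdot,\varphi_i^0)$ has orbital integrals $h$.

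For $c\in\Omega_i$, let $\fK_c$ be the group $\fK$ of the centralizer of $X_c$, and let $\fK_c'$ be the set of its elements whose datum is equivalent to $\mathfrak e_i$. We define $\varphi_i$ and $\varphi_i^\un$ by the above construction, prescribing for $X$ above $c$
$$I(X,\varphi_i)=\frac1{|\fK_c|},\qquad I(X,\varphi_i^\un)=\frac1{|\fK_c|}\sum_{\kappa\in\fK_c'}\kappa(\inv(X_c,X)).$$
Then (1) is clear, and (2) and (3) follow from the orthogonality of characters. For $Y\in\fg_{i+1}(k)$ above $c$ we have $\kappa_Y\in\fK'_c$. So (T1) gives $\sum_X\Delta(Y,X)I(X,\varphi_i^\un)=1$, which is also the stable orbital integral of $\varphi_{i+1}$ at $Y$. Both sides vanish when $Y$ is not above $\Omega$. This proves (4).
\end{proof}

There are only finitely many elliptic endoscopic data over $k$. Hence, by Lemma \ref{fourier}, for small $t$ the functions $f_t[\varphi_i]$ and $f_t[\varphi_i^\un]$ are supercusp forms which satisfy (2), (3) and (4) on the groups.

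\subsection{Functions which detect generic representations}

\begin{lem}\label{generic}
Let $\sigma$ be an irreducible representation of $G_\ell(k)$ which is generic for some Whittaker datum. There are functions $f_i\in C_c^\infty(G_i(k))$ $(0\le i\le\ell)$ such that $f_i$ has non-negative trace on every admissible representation, $f_i$ matches $f_{i+1}$, and $\tr\sigma(f_\ell)>0$.
\end{lem}

\begin{proof}
Now let $\Omega$ be a compact open neighborhood of $0$ in $\fc_0(k)$. Let $\mathcal U_i$ be the union of the $G_i(k)$-orbits of the elements $X_c$, $c\in\fc_i(k)$. The map $(g,c)\mapsto\operatorname{Ad}(g)X_c$ is smooth. So $\mathcal U_i$ is open, consists of regular (not necessarily semisimple) elements, and maps submersively onto $\fc_i(k)$. Integration along the fibres of a submersion preserves $C_c^\infty$. As in the previous proof, we find $\varphi_i\ge0$ in $C_c^\infty(\mathcal U_i)$ whose fibre integral is $1_{\Omega_i}$.

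For regular semisimple $c$, the orbital integral of $\varphi_i$ is $1_{\Omega_i}(c)$ at $X_c$, and is zero at the other orbits above $c$. By (T1), $\varphi_i$ matches $\varphi_{i+1}$.

In the local character expansion of $\sigma$, some regular nilpotent orbit has a positive coefficient (\cite{Ro}, \cite{MW1}, and \cite{Va} for $p=2$). The set $\mathcal U_\ell$ contains exactly one nilpotent orbit. It is regular, and the integral of $\varphi_\ell$ over it is positive. The $k$-points of the adjoint group permute the regular nilpotent orbits transitively and preserve stable orbital integrals. So, after replacing $\varphi_\ell$ by a conjugate, we have $\tr\sigma(f_t[\varphi_\ell])>0$ for all small squares $t$. Put $f_i=f_t[\varphi_i]$ and apply Lemma \ref{fourier}.
\end{proof}

\subsection{Elementary functions}\label{split}
Let $\mathcal I_i$ be the standard Iwahori subgroup of $G_i(k)$, and let $x\in X_*(T)$ be strictly dominant for $G_i$. Every element of $\mathcal I_ix(\varpi)\mathcal I_i$ is conjugate to an element of $x(\varpi)T(\cO)$, and hence is split and strongly regular. A suitable positive multiple $h_{i,x}$ of the characteristic function of this double coset has the following standard properties (cf.\ \cite{Ca}, \cite{La}).
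\begin{itemize}
\item Its orbital integral at $\gamma\in T(k)$ is $1$ if $\gamma$ is $W_i$-conjugate to an element of $x(\varpi)T(\cO)$, and is $0$ otherwise.
\item $\tr\pi(h_{i,x})$ is the trace of $x(\varpi)$ on the $T(\cO)$-invariants of the normalized Jacquet module of $\pi$, for the Borel subgroup contracted by $x(\varpi)$.
\end{itemize}
So $x\mapsto\tr\pi(h_{i,x})$ is a finite sum of quasi-characters of $X_*(T)$. The sum is non-empty if and only if $\pi^{\mathcal I_i}\ne0$.

Let $W^i$ be the set of elements of $W_i$ which send the dominant chamber of $G_i$ into that of $G_{i+1}$. Since the transfer factor is constant on $T$, the function $h_{i,x}$ matches
$$h'_{i,x}=\sum_{w\in W^i}h_{i+1,wx}.$$

\section{Cusp forms attached to Hecke characters}\label{base}

For each $j$ choose a prime $p_j\equiv n_j+1\bmod 2n_j$ which is unramified in $F$, the $p_j$ being distinct. The subfield $M_j$ of degree $n_j$ of $\Q(\zeta_{p_j})$ is a CM field, since $(p_j-1)/n_j$ is odd. The fields $K_j=FM_j$ are cyclic of degree $n_j$ over $F$ and are linearly disjoint. By Chebotarev's theorem we can fix a set $\Sigma$ of two finite places of $F$, prime to $6\prod_jn_j$, which are inert in every $K_j$.

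Let $v\in\Sigma$. Embed $K_{j,v}$ in the matrix algebra of size $n_j$ over $F_v$ by means of an integral basis. Choose an integral element $b_j\in K_{j,v}$ of trace zero whose reduction generates the residue extension. Define $X^0\in\fg_\ell(F_v)=\bigoplus_j\mathfrak{sl}_{n_j}(F_v)$ by
$$B(X^0,Y)=\sum_j\tr(b_jY_j).$$
It is elliptic. After a small perturbation of the $b_j$, its image in $\fc_0$ is regular semisimple. Apply Lemma \ref{elliptic} to $X^0$, take $t=\varpi_v^N$ with $N$ even and sufficiently large, and put
$$f_{i,v}=f_t[\varphi_i],\qquad f_{i,v}^\un=f_t[\varphi_i^\un]\qquad(v\in\Sigma).$$

\begin{prop}\label{start}
There is a cuspidal automorphic representation $\sigma$ of $G_\ell(\A)$ with the following properties.
\begin{enumerate}
\item Its infinitesimal character is $\lambda$ at every embedding $F\hookrightarrow\C$.
\item At every finite place it is generic for some Whittaker datum.
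\item $\tr\sigma_v(f_{\ell,v})>0$ for $v\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: automorphic induction.} Since $M_j$ is a CM field, it has a unitary Hecke character with archimedean component $\prod_a(z_a/|z_a|)^{k_{\beta_{j,a}}}$. Let $\chi_j^0$ be its composite with the norm from $K_j$. We will take $\chi_j=\chi_j^0\xi_j$ with $\xi_j$ of finite order. Let $\Pi_j$ be the automorphic induction of $\chi_j$ to $GL_{n_j}(\A)$ (\cite{AC}, \cite{He}), and put $\Pi=\bigotimes_j\Pi_j$.

Let $C$ be the centre of $\prod_jGL_{n_j}$. The central character of $\Pi$ is $\omega=\omega^0\cdot\xi|_{C(\A)}$. Here $\xi=\prod_j\xi_j$, and $\omega^0$ is the central character obtained for $\xi=1$. As $K_j$ is totally imaginary, $\Pi_\infty$ does not depend on $\xi$. By \eqref{lambda} its infinitesimal character is $\lambda$ at every embedding.

The central character of $\Pi_j$ is trivial at a complex place, and is $\prod_a\operatorname{sgn}^{k_{\beta_{j,a}}+1}$ at a real place. The element $-1$ of $SL_{n_j}$ is $\prod_a\beta_{j,a}^\vee(-1)$. So a product of such elements lies in $Z$ exactly when the sum of the coroots involved lies in $2X_*(T)$. By Lemma \ref{parity}, $\omega^0$ is trivial on $Z(F_\infty)$.

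\emph{Step 2: the choice of $\xi$.} We claim that we can have $\omega|_{Z(\A)}=1$ while prescribing $\xi$ arbitrarily on
$$P=\prod_{v\in\Sigma}\prod_j(1+\varpi_v\cO_{K_{j,v}}).$$
By the choice of $\Sigma$, the compact subgroups $Z(\A)$ and $P$ of $\prod_j\A_{K_j}^\times$ intersect trivially. Characters extend from closed subgroups of profinite abelian groups, and $\omega^0$ is trivial on $Z(F)Z(F_\infty)$. Hence it suffices to show that the kernel of the reciprocity map
$$Z(\A)\times P\longrightarrow\prod_j\Gal(K_j^{\rm ab}/K_j)$$
is $Z(F)Z(F_\infty)$.

Let $y$ be in the kernel. Its finite part $y_f$ lies in the closure of the unit group $\mathcal E=\prod_j\cO_{K_j}^\times$. By Chevalley's theorem \cite{Ch}, every subgroup of finite index of $\mathcal E$ contains a congruence subgroup of modulus prime to $\Sigma$. So this closure is $\mathcal E\otimes\widehat\Z$, and it injects into the ideles away from $\Sigma$. Since $y_f^{12}$ is trivial away from $\Sigma$, we get $y_f^{12}=1$. The torsion subgroup of $\mathcal E\otimes\widehat\Z$ is that of $\mathcal E$, so $y_f$ is a global element. It lies in $Z(F_v)$ for finite $v\notin\Sigma$, and therefore in $Z(F)$. This proves the claim.

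We choose $\xi$ so that, for $v\in\Sigma$,
$$\chi_{j,v}(1+y)=\psi\big(\operatorname{Tr}(\varpi_v^{-N}b_jy)\big)\qquad(y\in\varpi_v^{N/2}\cO_{K_{j,v}}).$$
Then $\Pi_{j,v}$ is the supercuspidal representation which Howe's construction \cite{Ho} attaches to a tame twist of $\chi_{j,v}$; see \cite{BH}. In particular it contains the character $1+Y\mapsto\psi(\tr(\varpi_v^{-N}b_jY))$ of the principal congruence subgroup of level $\varpi_v^{N/2}$. As $N$ is large, $\Pi_v$ contains the character $\psi_{X^0}$ of $J_t$. Moreover $\Pi$ is cuspidal, and hence generic.

\emph{Step 3: descent to $G_\ell$.} Put $G^+=(\prod_jGL_{n_j})/Z$ and $C'=C/Z$. In suitable coordinates, $C\to C'$ raises the coordinates to powers which divide $12$. By the Grunwald--Wang theorem, $C(\A)/C(F)Z(\A)$ is therefore a closed subgroup of $C'(\A)/C'(F)$. So $\omega$ extends to a unitary character $\omega'$ of the latter group. By Hilbert's Theorem 90, the sequence
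$$1\to C\to\Big(\prod_jGL_{n_j}\Big)\times C'\to G^+\to1$$
is exact on $F$-points and on $\A$-points. Thus $\Pi\otimes\omega'$ is a cuspidal representation $\Pi^+$ of $G^+(\A)$.

Take a non-zero form $\phi\in\Pi^+$ which transforms by $\psi_{X^0}$ under $J_t$ at both places of $\Sigma$. By weak approximation, $\phi(g)\ne0$ for some $g$ with trivial components at $\Sigma$. The function $h\mapsto\phi(hg)$ is a non-zero cusp form on the derived group $G_\ell$ of $G^+$, with the same equivariance. Let $\sigma$ be an irreducible cuspidal representation onto which it has a non-zero projection. Then (1) holds, and (3) follows from \eqref{positive}. At a finite place, $\sigma_v$ is a constituent of $\Pi_v^+|_{G_\ell(F_v)}$. These constituents are conjugate under $G^+(F_v)$ and one of them is generic, which gives (2).
\end{proof}

We now fix the remaining places and functions. Let $S\supset\Sigma$ be a finite set of finite places outside which $\sigma_v$ has a $G_\ell(\cO_v)$-fixed vector and (T4) holds for all $i$. For $v\in S\setminus\Sigma$, let $f_{i,v}$ be the functions which Lemma \ref{generic} attaches to $\sigma_v$.

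By Hermite's theorem, $F$ has only finitely many non-trivial Galois extensions of degree at most $|W|$ which are unramified at the finite places outside $S$. Choose a non-empty finite set $U$ of finite places, disjoint from $S$, such that none of these extensions is split at all places of $U$.

We call a cuspidal automorphic representation $\pi$ of $G_i(\A)$ \emph{good} if it satisfies the following conditions.
\begin{enumerate}
\item[(a)] At each embedding of $F$, its infinitesimal character is represented by an element of $W\lambda$.
\item[(b)] $\tr\pi_v(f_{i,v})>0$ for all $v\in S$.
\item[(c)] $\pi_v$ has a non-zero vector fixed by $\mathcal I_i$ for $v\in U$, and by $G_i(\cO_v)$ for finite $v\notin S\cup U$.
\end{enumerate}
By construction, $\sigma$ is a good representation of $G_\ell(\A)$.

\section{Arthur's invariant trace formula and a comparison}\label{trace}

Let $f=\bigotimes f_v$ be a test function on a semisimple group over $F$ which is $K$-finite at infinity. Suppose that $f_v$ is a supercusp form at two places and is supported on the strongly regular set at a third place. Then the invariant trace formula \cite[Theorem 7.1]{Ar2} equates
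$$I(f)=\sum_{\pi\ {\rm cuspidal}}m(\pi)\tr\pi(f)$$
with the sum of the strongly regular elliptic terms. By \cite{Lan} and \cite[\S6]{KS}, this sum can be written as
\begin{equation}\label{prestab}
I(f)=\tau\sum_\gamma\ \sum_{\kappa\in\fK(T_\gamma/F)}O_\gamma^\kappa(f).
\end{equation}
Here $\tau$ is the Tamagawa number, $\gamma$ runs over the strongly regular elliptic stable classes of the quasi-split inner form, $T_\gamma$ is the centralizer, and $O_\gamma^\kappa(f)$ is a product of local $\kappa$-orbital integrals. By the same references, the terms whose datum is a given $\mathfrak e$ add up to a non-zero multiple of $\sum_\delta SO_\delta(f^{\mathfrak e})$. Here $f^{\mathfrak e}$ matches $f$, and $\delta$ runs over the elliptic stable classes of the endoscopic group whose image is strongly regular.

Fix $i<\ell$ and put $H=G_{i+1}$. Let $(f_\infty,f_\infty^H)$ be a matching pair of $K$-finite functions, and let $x=(x_v)_{v\in U}$ be a family of cocharacters which are strictly dominant for $G_i$. We define $f$ on $G_i(\A)$ and $f^H$ on $H(\A)$ as follows.
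\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|ccccc}
 & $\infty$ & $v\in\Sigma$ & $v\in S\setminus\Sigma$ & $v\in U$ & other $v$\\ \hline
$f$ & $f_\infty$ & $f_{i,v}^\un$ & $f_{i,v}$ & $h_{i,x_v}$ & $1_{G_i(\cO_v)}$\\
$f^H$ & $f^H_\infty$ & $f_{i+1,v}$ & $f_{i+1,v}$ & $h'_{i,x_v}$ & $1_{H(\cO_v)}$
\end{tabular}
\end{center}
These functions match at every place, and \eqref{prestab} applies to both of them.

\subsection{Geometric side}

\begin{prop}\label{geom}
We have $I(f)=c\,I(f^H)$, where $c\ne0$ is independent of $x$ and of $(f_\infty,f^H_\infty)$.
\end{prop}

\begin{proof}
Suppose that $O_\gamma^\kappa(f)\ne0$, and let $(s,\varrho)$ be the datum of $\kappa$. By (T4), $\varrho$ is unramified at the finite places outside $S\cup U$. The torus $T_\gamma$ splits at each place of $U$, so $\varrho$ is trivial on the decomposition groups there. By the choice of $U$ we get $\varrho=1$. By Lemma \ref{elliptic}(3), the datum $(s,1)$ is equivalent to $(s_i,1)$ over $F_v$ for $v\in\Sigma$. This means that $s$ is conjugate to $s_i$ modulo the centre, so the two data are equivalent over $F$. Hence only $\mathfrak e_i$ contributes, and $I(f)$ is a non-zero multiple of $\sum_\delta SO_\delta(f^H)$. The regularity condition on $\delta$ is automatic, because of the places in $U$.

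Next we apply \eqref{prestab} to $f^H$. Suppose that $O_\delta^\kappa(f^H)\neq0$, and let $v\in\Sigma$. Since $f^H_v$ is a supercusp form, $T_\delta$ is anisotropic over $F_v$. Hence $\fK(T_\delta/F)$ is a subgroup of $\fK(T_\delta/F_v)$. By Lemma \ref{elliptic}(2) we get $\kappa=1$. So $I(f^H)$ is also a non-zero multiple of $\sum_\delta SO_\delta(f^H)$.
\end{proof}

\subsection{Spectral side}
Let $I_\lambda(f)$ and $I_\lambda(f^H)$ be the parts of $I(f)$ and $I(f^H)$ which come from the representations satisfying condition (a). The level of $f$ and $f^H$ does not depend on $x$. So, by Harish-Chandra's finiteness theorem, these are sums over fixed finite sets of representations.

\begin{prop}\label{spec}
We have $I_\lambda(f)=c\,I_\lambda(f^H)$.
\end{prop}

\begin{proof}
We separate the infinitesimal characters as in \cite[Chapter 2, \S15]{AC}. The real vector space $\mathfrak h$ of Arthur's multiplier theorem \cite{Ar1} is the same for $G_i(F_\infty)$ and $H(F_\infty)$, because both groups are split with maximal torus $T$. Let $\alpha\in C_c^\infty(\mathfrak h)$ be invariant under the complex Weyl group of $G_i(F_\infty)$. By that theorem there are $K$-finite functions whose traces are those of $f_\infty$ and $f_\infty^H$ multiplied by $\widehat\alpha(\nu)$, where $\nu$ is the infinitesimal character. They match by (T5). So Proposition \ref{geom} gives
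$$\sum_\nu a_\nu\widehat\alpha(\nu)=0,$$
where $\nu$ runs over the infinitesimal characters of $G_i(F_\infty)$, and $a_\nu$ is the contribution of $\nu$ to $I(f)-c\,I(f^H)$.

We have $\sum|a_\nu|<\infty$. The $\nu$ which occur come from unitary representations containing one of finitely many $K$-types. Thus they have bounded real part, and $-\bar\nu$ is Weyl conjugate to $\nu$. On the space of such Weyl orbits, the functions $\widehat\alpha$ tend to zero at infinity and form a self-adjoint algebra which separates points and has no common zero. By the Stone--Weierstrass theorem every $a_\nu$ is zero.
\end{proof}

For an irreducible admissible representation $\sigma_\infty$ of $H(F_\infty)$ with character $\Theta_{\sigma_\infty}$, and for $\gamma\in T(F_\infty)$ strongly regular in $G_i$, put
$$A_{\sigma_\infty}(\gamma)=\sum_{w\in\prod_{v\mid\infty}W_i}\big(|D_H|^{1/2}\Theta_{\sigma_\infty}\big)(w\gamma).$$

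\begin{lem}\label{arch}
A non-empty finite linear combination of the functions $A_{\sigma_\infty}$ with positive coefficients is not identically zero.
\end{lem}

\begin{proof}
Let $A^-$ be the open negative chamber for $G_i$ in the identity component of the $\R$-split part of $T(F_\infty)$. For each $w$, the elements of $wA^-$ contract a unique maximal unipotent subgroup of $H(F_\infty)$ normalized by $T$. Let $\fn_w$ be its complexified Lie algebra and $\delta_w$ the corresponding modulus character. By \cite[Theorem 3.6]{HS}, for $\gamma\in A^-$,
$$\big(|D_H|^{1/2}\Theta_{\sigma_\infty}\big)(w\gamma)=\delta_w(w\gamma)^{-1/2}\sum_q(-1)^q\tr\big(w\gamma\mid H_q(\fn_w,\sigma_\infty)\big).$$
This expresses our combination as a finite signed sum of quasi-characters of $\gamma$. By Casselman's subrepresentation theorem, $H_0(\fn_w,\sigma_\infty)\ne0$. By \cite[Proposition 2.32]{HS}, every exponent of $H_q$ with $q>0$ is the sum of an exponent of $H_0$ and a non-empty sum of roots in $\fn_w$. So on $wA^-$ it has strictly smaller absolute value than some exponent of $H_0$.

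Fix $\gamma_0\in A^-$. Among all the quasi-characters which occur, for all $\sigma_\infty$, $w$ and $q$, choose one whose absolute value at $\gamma_0$ is maximal. It occurs only with $q=0$, so its total coefficient is positive. Distinct quasi-characters are linearly independent on $A^-$, and the lemma follows.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{prop}\label{step}
If $G_{i+1}(\A)$ has a good representation, then so does $G_i(\A)$.
\end{prop}

\begin{proof}
We keep the notation of Section \ref{trace}. Suppose that $\pi$ has a non-zero contribution to $I_\lambda(f)$. It satisfies (a) and (c). It satisfies (b) at $S\setminus\Sigma$, because the traces there are non-negative. It satisfies (b) at $\Sigma$ by Lemmas \ref{fourier}(1) and \ref{elliptic}(1). Hence $\pi$ is good, and it suffices to show that $I_\lambda(f)\ne0$ for some $x$ and $f_\infty$.

Suppose the contrary. Let $\sigma'$ run over the cuspidal representations of $H(\A)$ which satisfy (a), and put
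$$b(\sigma')=m(\sigma')\prod_{v\notin U,\ v\nmid\infty}\tr\sigma'_v(f_v^H),\qquad
J_{\sigma'}(x)=\prod_{v\in U}\tr\sigma'_v(h'_{i,x_v}),$$
$$\Theta_x=\sum_{\sigma'}b(\sigma')J_{\sigma'}(x)\,\Theta_{\sigma'_\infty}.$$
The last sum is finite. By Proposition \ref{spec}, $\Theta_x(f_\infty^H)=0$ for every matching pair of $K$-finite functions. Taking $f_\infty=0$, we see from (T5) that $\Theta_x$ is stable.

By the Weyl integration formula, $\Theta_x(f_\infty^H)$ is then a non-zero multiple of the integral of $f_\infty$ against the locally integrable function
$$\gamma\longmapsto|D_{G_i}(\gamma)|^{-1/2}\sum_\delta\Delta(\delta,\gamma)\,|D_H(\delta)|^{1/2}\Theta_x(\delta),$$
where $\delta$ runs over the stable classes of $H(F_\infty)$ related to $\gamma$. Every $K$-finite $f_\infty$ occurs in a matching pair, and these functions are dense. So the displayed function vanishes on the strongly regular set. For $\gamma\in T(F_\infty)$, the classes $\delta$ are those of the elements $w\gamma$, and $\Delta$ is constant. We obtain
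\begin{equation}\label{vanish}
\sum_{\sigma'}b(\sigma')J_{\sigma'}(x)A_{\sigma'_\infty}=0\qquad\text{for all }x .
\end{equation}

We have $b(\sigma')\ge0$ for all $\sigma'$. By Section \ref{split}, $J_{\sigma'}=\sum_\chi n(\sigma',\chi)\chi$, where $\chi$ runs over the quasi-characters of $X_*(T)^U$ and the $n(\sigma',\chi)$ are non-negative integers. Distinct quasi-characters are linearly independent on the strictly dominant cone. So \eqref{vanish} gives
$$\sum_{\sigma'}b(\sigma')\,n(\sigma',\chi)\,A_{\sigma'_\infty}=0\qquad\text{for every }\chi .$$
For a good $\sigma'$ we have $b(\sigma')>0$, and $n(\sigma',\chi)>0$ for some $\chi$. This contradicts Lemma \ref{arch}.
\end{proof}

We can now prove Theorem \ref{main}. By Section \ref{base} and Proposition \ref{step}, $G(\A)=G_0(\A)$ has a good representation $\pi$. The representation $\pi_\infty$ is unitary and has the same infinitesimal character as $E_\mu\simeq E_\mu^\vee$. The group $G(F_\infty)$ is connected, since $G$ is simply connected. By the theorem of Salamanca-Riba \cite{SR}, an irreducible unitary representation with the infinitesimal character of a finite-dimensional representation is one of the cohomologically induced modules of Vogan and Zuckerman. Hence $H^*(\fg_\infty,K_\infty;\pi_\infty\otimes E_\mu)\ne0$ by \cite{VZ}.

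Let $K_f$ be a compact open subgroup of the finite adelic points of $G$, and put $\Gamma=G(F)\cap K_f$. By strong approximation, $G(F)\bs G(\A)/K_f=\Gamma\bs G(F_\infty)$. Therefore
$$\dim H^*_\cusp(\Gamma,E_\mu)\ge\dim\pi_f^{K_f}.$$
By (b), $\pi_v$ is supercuspidal for $v\in\Sigma$, and so it is infinite-dimensional. Thus the right hand side tends to infinity as $K_f$ shrinks. \qed

\section{Applications}\label{appl}

\subsection{Inner forms; proof of Theorem \ref{inner}}
We use the inner twisting to identify $G'(F_v)$ with $G(F_v)$ at all places which are not real. Since $-1\in W$, both groups have discrete series at each real place $v$. Let $e_v$ and $e'_v$ be their Euler--Poincar\'e functions for $V_\mu$ \cite{CD}. The trace of such a function on a representation $\pi_v$ is the Euler characteristic of the $(\fg,K)$-cohomology of $\pi_v\otimes V_\mu$. The stable orbital integrals of $e_v$ and $e_v'$ agree up to a non-zero constant \cite[Lemma 3.1]{Ko2}.

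We define $f$ on $G(\A)$ and $f'$ on $G'(\A)$ as follows. At the real places we take $e_v$ and $e'_v$. At the other places we take the same function on both groups, namely $f_{0,v}$ for $v\in S$, $h_{0,x_v}$ for $v\in U$, $1_{G(\cO_v)}$ at the remaining finite places, and an arbitrary $K$-finite function at the complex places. As in the second half of the proof of Proposition \ref{geom}, only $\kappa=1$ contributes to \eqref{prestab} for either function. Hence
$$I(f')=c'\,I(f),\qquad c'\ne0 .$$
Let $\pi$ be a good representation of $G(\A)$. By the linear independence of unitary characters \cite[Lemma 6.1]{LL}, the identity remains true when both sides are restricted to the representations which are isomorphic to $\pi$ at the complex places. The restricted sums are finite.

Let $v$ be real. Since $\mu$ is regular, the only irreducible unitary representations of $G(F_v)$ having cohomology with coefficients in $V_\mu$ are discrete series \cite{VZ}. Their cohomology lies in the middle degree. So all non-zero traces of $e_v$ on irreducible unitary representations have the same sign, and $\tr\pi_v(e_v)\ne0$.

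It follows that, after removing a fixed sign and the common factor from the complex places, the restricted sum for $G$ is a linear combination of quasi-characters of $x$ with non-negative coefficients. The contribution of $\pi$ is non-zero. So the sum does not vanish for some $x$.

Therefore $G'(\A)$ has a cuspidal representation $\pi'$ which is isomorphic to $\pi$ at the complex places, satisfies $\tr\pi'_v(e'_v)\ne0$ at the real places, and is supercuspidal at $\Sigma$. By the K\"unneth formula, $\pi'_\infty\otimes E_\mu$ has non-zero cohomology. Since $G'(F_\infty)$ is not compact, strong approximation holds, and we conclude as in Section \ref{proof}.

Finally, in types $G_2$, $F_4$ and $E_8$ we have $\operatorname{Aut}G=G_{\rm ad}=G$. So every form is inner, and $H^1(F_v,G)$ is trivial for finite $v$ by Kneser's theorem. \qed

\subsection{Lattices in complex exceptional groups; proof of Corollary \ref{lattice}}
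These groups have real rank at least $2$. By Margulis' arithmeticity theorem \cite{Ma}, $\Lambda$ is commensurable with an arithmetic subgroup of a group $G'$ of the same type over a number field $F$, where $F$ has one complex place and $G'$ is compact at the real places. Let $\Gamma_0$ be a congruence subgroup of $G'(F)$. Put $\Lambda_0=\Lambda\cap\Gamma_0$ and $E=E_\rho$. The group $\Lambda_0$ is Zariski dense in $\operatorname{Res}_{F/\Q}G'$, so it acts irreducibly on $E$.

For every congruence subgroup $\Gamma$, the restriction map $H^*(\Gamma,E)\to H^*(\Gamma\cap\Lambda_0,E)$ is injective, because the index is finite. The corollary now follows from Theorem \ref{inner}. \qed

\end{document}
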